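\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Properly embedded minimal surfaces]{Complete three-manifolds contain properly embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Riemannian $3$-manifold contains a properly embedded minimal surface. This answers a question of Mazet and Rosenberg. Nothing is assumed about the curvature, the volume, or the ends of the manifold.
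\end{abstract}

\maketitle

\section{Introduction}

By the min-max theory of Almgren and Pitts \cite{Pitts}, a closed Riemannian $3$-manifold contains a closed embedded minimal surface. A complete noncompact one need not contain any minimal surface of finite area. Chodosh and Ketover \cite{CK} found properly embedded minimal planes in asymptotically flat $3$-manifolds without closed minimal surfaces. They pointed out that for an arbitrary complete metric of infinite volume on $\R^3$, the existence of an unbounded minimal surface of whatever topology was open. Mazet and Rosenberg \cite[Section 1]{MR} went on to ask whether every complete noncompact Riemannian $3$-manifold contains a properly embedded minimal surface. We show that it does.

\begin{theorem}\label{main}
Every complete Riemannian $3$-manifold contains a properly embedded minimal surface.
\end{theorem}

Here $(M,g)$ is smooth, connected and without boundary, and it need not be orientable. The surface is nonempty, smooth and without boundary, and it is complete because it is proper. If $M$ contains no closed minimal surface, the surface is unbounded. So asymptotic flatness can be dropped altogether from the existence theorem of \cite{CK}, if one gives up control of the topology of the surface and of a point on it.

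To prove Theorem \ref{main} we may assume that $M$ is noncompact and that
\begin{equation}\tag{H}\label{H}
\begin{gathered}
\text{$M$ contains no properly embedded minimal surface}\\
\text{which is stable or has finite area.}
\end{gathered}
\end{equation}
In this case we prove more.

\begin{theorem}\label{dense}
Let $(M^3,g)$ be complete and noncompact and satisfy \eqref{H}. Given finitely many nonempty open subsets of $M$, there is a properly embedded minimal surface which meets all of them.
\end{theorem}

The general results known so far produce surfaces of finite area. Gromov \cite{Gromov} showed that a complete manifold either contains a complete minimal hypersurface of finite volume or has a (singular) strictly mean convex foliation of each compact domain; see Song \cite{Song} for a detailed proof. The first alternative holds when the volume is finite, by Chambers--Liokumovich \cite{CL}, and when there is a compact mean concave domain, by Montezuma \cite{Montezuma} and \cite{Song}. The second alternative contains $\R^3$, the Cartan--Hadamard manifolds, and the manifolds of \cite{CK,MR}, and for it no general existence theorem was available. The analogous problem for proper geodesics in a complete plane was solved by Bangert \cite{Bangert}.

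One difficulty is that there are asymptotically conical $3$-manifolds in which every unbounded minimal surface has infinite index (see \cite[Section 1]{CK}). Thus minimization and min-max with a fixed number of parameters cannot suffice. The degree theory of \cite{CK,MR} avoids this problem, but to take a proper limit of the resulting disks one needs local area bounds, and these come from the geometry at infinity. We will instead let the area and the genus grow as fast as they need to.

\subsection{Related constructions}
Proper minimal \emph{immersions} into mean convex domains of $\R^3$ were constructed by Alarc\'on, Drinovec Drnov\v{s}ek, Forstneri\v{c} and L\'opez \cite{ADFL}, who push the boundary outwards in many small steps. We take this overall strategy from their work. Their tools come from complex analysis and are not available for a general metric, and their surfaces intersect themselves.

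To remove intersections we use Scherk's singly periodic surfaces, following Kapouleas \cite{Kap97,Kap11}. Proposition \ref{handles} below is a version of the general desingularization theorem that he announced and outlined in \cite{Kap11}. The statement is essentially his. We include a proof because we know of no complete published one. Kapouleas also observed \cite[Section 1]{Kap11} that this theorem is not enough to make a general immersed surface embedded, because of triple points. A main point of our construction is to get around this obstacle.

\subsection{On the argument for Theorem \ref{main}}
The \emph{load} of a closed immersed surface is the image in $M$ of the support of its mean curvature. We start with a union of small spheres and push its load to infinity, keeping the surface closed and embedded at each stage.

Suppose that $x_0$ lies on a strictly mean convex surface $\{f=0\}$. Through any tangent plane near $x_0$ there is a small closed surface whose load lies in $\{f>0\}$. We call it an anchor. The load of a given surface near $x_0$ can be traded for a large number of tiny catenoidal necks, each leading to its own anchor. This moves the load into $\{f>0\}$ from a neighborhood of $x_0$ whose size does not depend on the surface.

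The anchors cross each other and the old surface, with many triple points. However, we arrange that they can be ordered so that no anchor meets the waist of a later neck. We can then merge them with the old surface one at a time, at finer and finer scales. Each step involves only two embedded surfaces, and so has no triple points.

The points from which the load cannot be moved form a closed set which obeys the maximum principle for minimal surfaces. We use \eqref{H} to confine such sets, and this lets us push the load out of every compact set for good.

\subsection{Organization of the paper}
In Section \ref{sec:barriers} we construct the barriers that confine these sets. Section \ref{sec:pert} contains a perturbation lemma. Necks and anchors are constructed in Section \ref{sec:necks}, and intersections are removed in Section \ref{sec:handles}. We prove Theorems \ref{main} and \ref{dense} in Section \ref{sec:main}, and comment on what remains open in Section \ref{sec:remarks}.

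\section{Barriers}\label{sec:barriers}

In this section we assume \eqref{H}. Our sign convention is that Euclidean balls have boundaries of positive mean curvature. Fix an exhaustion $\emptyset=K_0\subset K_1\subset\cdots$ of $M$ by smooth compact domains with $K_k\subset\Int K_{k+1}$.

\begin{definition}
A point $x$ of a closed set $Z$ is \emph{exposed} if there is a smooth function $f$ near $x$ such that $f(x)=0$, $\nabla f(x)\neq0$, $f\le0$ on $Z$ near $x$, and the boundary of $\{f\le 0\}$ has positive mean curvature at $x$. The set $Z$ is \emph{$K$-trapped} if $Z\supset K$ and no point of $Z\setminus K$ is exposed.
\end{definition}

Away from $K$ these are the $(2,0)$ sets of White \cite{White}. A union of two $K$-trapped sets is $K$-trapped. Our goal is the following.

\begin{proposition}\label{barriers}
There are closed sets $\emptyset=F_0\subset F_1\subset\cdots$ with $K_k\subset F_k$ such that every $K_k$-trapped set contained in $F_{k+1}$ is contained in $F_k$.
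\end{proposition}

We will use the following result \cite[Corollary 2.2]{Song} (cf.\ \cite{Montezuma,Gromov}).

\begin{theorem}\label{song}
If a complete Riemannian $3$-manifold contains a compact domain with smooth, strictly mean concave boundary, then it contains a complete embedded minimal surface of finite area.
\end{theorem}

Such a surface is proper, by the lower bound for the area of intrinsic balls. So under \eqref{H} there is no such domain.

A set is \emph{outward minimizing} if enlarging it within a compact set does not decrease its perimeter there. Let $K=K_k$ with $k\ge1$. An \emph{envelope} of $K$ is an outward minimizing closed domain $F$, with $K\subset F\neq M$, whose boundary is $C^1$, has locally bounded weak mean curvature, and is minimal outside $K$. Then $\partial F$ is locally a $W^{2,p}$ graph, and $0\le H\le\max|H_{\partial K}|$ almost everywhere. A minimal component of an outward minimizing boundary is stable. Hence every component of $\partial F$ meets $K$, by \eqref{H}.

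\begin{lemma}[Compactness]\label{compact}
Let $K=K_k$ with $k\geq 0$. Let $F^j\supset K$ be closed sets which, in $\Int K_j$, are outward minimizing domains with $C^1$ boundary. Suppose that the boundaries $\partial F^j$ meet a fixed compact set, and that their mean curvatures are locally uniformly bounded and tend to zero locally uniformly in $M\setminus K$. Then $K\ne\emptyset$, and a subsequence converges to an envelope of $K$, locally in $C^1$ and with multiplicity one.
\end{lemma}

\begin{proof}
Comparison with $F^j\cup B_r$ gives local quadratic area bounds. If a sheet of $\partial F^j$ is moved outwards as a graph, its area does not decrease, as we see by adding the region it sweeps out to $F^j$. Thus any smooth minimal limit of such sheets is stable. In particular, if the $\partial F^j$ did not satisfy uniform local $C^{1,\alpha}$ estimates, the usual blow-up would give a nonflat complete two-sided stable minimal surface in $\R^3$, contradicting \cite{FCS}. So a subsequence converges locally as a finite union of ordered graphs.

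Two adjacent sheets cannot touch in the limit if the region between them lies outside $F^j$. Indeed, filling that region over a disk of small radius $r$ would save area $(2\pi+o(1))r^2$ at a cost of $o(r^2)$. So at most two sheets touch at a point, and $F^j$ lies between them. Both have $H\ge0$. By the strong maximum principle their limits coincide and are minimal near the point. The set of such points is open and closed in the limit surface, and it misses $K$ since $K\subset F^j$. It is therefore a properly embedded stable minimal surface, or empty. By \eqref{H} it is empty.

The convergence thus has multiplicity one. The limit is an outward minimizing domain whose boundary is nonempty and is minimal outside $K$. By \eqref{H}, $K\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{barriers}]
\emph{Step 1: nested envelopes exist.} Choose smooth $h_j>0$ with $h_j\to0$ in $C^\infty_{\rm loc}$ and $h_j>|H_{\partial K_j}|$ on $\partial K_j$. For $1\le k<j$, let $E^j_k$ be the largest minimizer of $\Per(E)+\int_Eh_j$ among sets with $K_k\subset E\subset K_j$. These sets increase with $k$, by the submodularity of perimeter. They avoid $\partial K_j$, since cutting off a thin collar would lower the functional. Outside $K_k$ the boundary of $E_k^j$ is smooth with $H=-h_j<0$, so it touches $K_k$ by Theorem \ref{song}. Let $j\to\infty$. By the regularity theory for the obstacle problem (see \cite[Theorem 1.3]{HI}), we obtain nested $C^{1,1}$ domains, the $k$-th of which locally minimizes perimeter with obstacle $K_k$ and has a boundary point on $K_k$. They are envelopes.

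Let $\mu$ be a finite measure on $M$ with smooth positive density. By Lemma \ref{compact}, among nested sequences of envelopes $F_k$ of $K_k$ there is one that maximizes $\sum2^{-k}\mu(F_k)$. Put $F_0=\emptyset$. Let $Z\subset F_{k+1}$ be a nonempty $K_k$-trapped set. Since $F_k$ is $K_k$-trapped, we may assume that $Z\supset F_k$.

\emph{Step 2: $Z$ misses $\partial F_{k+1}$.} This is the strong barrier principle \cite[Theorem 7.3]{White}, which we prove for our less regular boundary. Suppose that $x\in Z\cap\partial F_{k+1}$. Then $x\notin K_k$. Write $F_{k+1}=\{z\le u\}$ over a small disk centered at $x$. Let $\varphi\le u$ be a small perturbation of $u$ on the boundary circle such that $z\le\varphi$ on the part of $Z$ over that circle. Let $v$ be the minimal graph with boundary values $\varphi$.

Consider graphs of small positive mean curvature with boundary values $\varphi+t$, and let $t$ decrease to $0$. A first point of contact with $Z$ would be exposed. Hence $Z\subset\{z\le v\}$ over the disk. Since $u$ is a supersolution, either $v<u$ in the interior or $v\equiv u$, and the first case is impossible at $x$. So $u$ is minimal and $\varphi=u$ is the only possible choice. This means that $Z$ contains the graph of $u$ over the circle. Therefore $Z\cap\partial F_{k+1}$ is a union of minimal components of $\partial F_{k+1}$, contradicting \eqref{H}.

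\emph{Step 3: $Z$ lies in an envelope.} We minimize outside a neighborhood of $Z$, as in \cite{Spadaro}. Let $Z_j$ be the closed $\eps_j$-neighborhood of $Z$, where $\eps_j\to0$ so fast that $Z_j\cap K_j\subset\Int F_{k+1}$. Let $E^j$ minimize perimeter among the subsets of $F_{k+1}$ which contain $Z_j\cap K_j$ and agree with $F_{k+1}$ outside $K_j$. Since $F_{k+1}$ is outward minimizing, the upper constraint is inactive and $E^j$ is outward minimizing in $\Int K_j$. Since $Z_j$ is a union of balls of equal radius, $\partial E^j$ is $C^{1,\alpha}$ there, with bounded weak mean curvature $H\geq0$ that vanishes off $Z_j$ (see \cite{BM}).

Let $x\in Z_j$ be a point where $\partial E^j$ is twice differentiable, and let $y\in Z$ be a nearest point. Touch $\partial E^j$ at $x$ from outside by a smooth surface with slightly smaller second fundamental form. Its inner parallel surface at distance $\eps_j$ is smooth near $y$ and touches $Z$ from outside at $y$. By the Riccati equation its mean curvature is at least that of the original surface minus $C\eps_j$, where $C$ is locally uniform. Hence $H(x)\le C\eps_j$ if $y\notin K_k$, and $H(x)\le\max|H_{\partial K_k}|+C\eps_j$ if $y\in K_k$.

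The sets $E^j$ contain a fixed point of $Z$ and omit a fixed point outside $F_{k+1}$, so Lemma \ref{compact} applies. It shows that $k\geq1$ and gives an envelope $F'$ of $K_k$ with $F_k\subset Z\subset F'\subset F_{k+1}$. By maximality $F'=F_k$.
\end{proof}

\section{Perturbation Theory}\label{sec:pert}

In this section we record how a surface responds to a change of its mean curvature. We allow immersions $X:\Sigma\to M$ of a closed surface which are \emph{piecewise smooth}: they are $C^{1,1}$, and are smooth up to the boundary on each component of the complement of finitely many disjoint circles.

Write $X$ and its perturbations as graphs of sections $u_0$ and $u_0+u$ of a smooth transverse line field over a smooth immersion. Let $\cH$ be the gradient of area with respect to a fixed smooth measure on $\Sigma$. This is a quasilinear operator in divergence form, and it vanishes exactly where the graph is minimal. For graphs of small slope in a nearly Euclidean chart its principal part is close to $-\Delta$.

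A \emph{control region} is an open set $W\subset\Sigma$ which meets every component and on which $X$ is smooth. Fix a smooth $\beta\ge0$, supported in $W$ and not identically zero on any component. The operator
\[
\cL=D\cH(u_0)+\kappa\beta
\]
is self-adjoint with Lipschitz leading coefficients. By unique continuation its eigenvalues increase strictly with $\kappa$. We fix $\kappa$ so that $\cL$ is invertible.

\begin{lemma}\label{pert}
\begin{enumerate}
\item If $e=\Div\Psi+e'$ with $\|\Psi\|_{C^{1/2}}+\|e'\|_{L^\infty}$ small, then
\[
\cH(u_0+u)+\kappa\beta u=\cH(u_0)+e
\]
has a unique small solution. It satisfies
\[
\|u\|_{C^{1,1/2}}\le C(\|\Psi\|_{C^{1/2}}+\|e'\|_{L^\infty}),\qquad
\|u\|_{C^0}\le C(\|\Psi\|_{L^4}+\|e'\|_{L^\infty}).
\]
On compact sets away from the support of $e$, it is small in each piecewise $C^k$ norm.
\item Using only $e\in C_c^\infty(W)$, one can make the images of two disjoint smooth compact pieces of $\Sigma$ transverse by an arbitrarily small perturbation. One can also prescribe arbitrary small values for the $1$-jet of $u$ at a given smooth point, with $e$ depending smoothly on these values.
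\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the inverse function theorem and the Schauder and $W^{1,4}$ estimates for equations in divergence form. The piecewise estimates are those for transmission problems \cite[Chapter III, \S16]{LU}.

For (2), let $\lambda$ be a combination of the values at two points, or of the components of the $1$-jet at one smooth point. Suppose that $\lambda(\cL^{-1}e)=0$ for all $e\in C^\infty_c(W)$. Then the distribution $\cL^{-1}\lambda$ vanishes on $W$. By unique continuation it is supported at these points. As $\lambda$ has order at most one, this forces $\lambda=0$. So the values and the $1$-jet can be prescribed at the linear level. The claims follow from the implicit function theorem and the parametric transversality theorem.
\end{proof}

Note that these perturbations create mean curvature only in $W$ and on the support of $e$. If the load and $X(\overline W)$ lie in an open set $V$ and $e$ is supported in $X^{-1}(V)$, then a small enough perturbation again has its load in $V$.

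\section{Necks and Anchors}\label{sec:necks}

In this section we join a small minimal disk to a closed surface by a catenoidal neck. We work in a chart $(x,z)\in\R^2\times\R$ in which $g$ is within $\eps$ of the Euclidean metric, where $\eps$ is a small absolute constant.

Let $C(q,P)$ be a smooth family of closed connected embedded surfaces, where $q$ is a point near the origin, $P$ is a plane through $q$ of slope at most $\eps$, and $C(q,P)$ is tangent to $P$ at $q$. The parameters range over a compact set. We assume that the loads, together with a control region of each surface, lie in a compact subset of an open set $T$. We also assume that, in a ball of fixed size about $q=(p,z_q)$, the surface is a single minimal graph $z=c(x)$, defined over a disk $D_{r_0}(p)$ and away from the control region.

Let $R$ be a minimal graph over $\overline{D}_\rho(p)$ which is tangent to $P$ at $q$. Let $a(x)$ be the affine function whose graph is $P$. Suppose that
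\[
\|R-a\|^*\le\Lambda\rho^2,\qquad 0<\tau\le\Lambda\rho^2,
\]
where $\|\cdot\|^*$ is the scale-invariant $C^{2,1/2}$ norm. Put $r=\max\{|x-p|,\tau\}$. We write $O^*(b)$ for a function whose scale-invariant $C^{2,1/2}$ norm on the dyadic annulus at radius $r$ is at most $Cb(r)$.

Consider the catenoid, for the constant metric $g(q)$, whose waist has radius $\tau$, is parallel to $P$, and is centered at $q+z_0e_z$. For $r\ge2\tau$ it consists of two graphs $a+z_0\pm v_\pm$, where
\begin{equation}\label{cat}
v_\pm=\lambda\tau\log(2r/\tau)+O^*(\eps\tau+\tau^3r^{-2}).
\end{equation}
Here $\lambda=1+O(\eps)$ is a constant, and the implied constants are absolute. We take $z_0=\lambda\tau\log(2\rho/\tau)$.

Let $r_1=\tau^{3/4}$. Let $\eta$ be a cutoff which is $0$ for $r\le r_1$ and $1$ for $r\ge2r_1$, and let $\chi$ be a cutoff which is $1$ for $r\le r_0/2$ and $0$ near $r=r_0$. The \emph{model surface} consists of the catenoid for $r\le r_1$, the lower and upper sheets
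\begin{equation}\label{sheets}
\begin{aligned}
z&=a+z_0-v_-+\eta\,(R-a), && r_1\le r\le\rho,\\
z&=a+\chi\,(z_0+v_+)+\eta\,(c-a), && r_1\le r\le r_0,
\end{aligned}
\end{equation}
and the rest of $C(q,P)$, on which we extend $r$ as a function comparable to $1$. Choose a transverse field on it which is normal to the catenoid near the waist and vertical on the two sheets.

\begin{lemma}[Necks]\label{neck}
If $\rho$ is small, depending on $\Lambda$, the chart and the family, then there is a function $w=O^*(\tau^{3/8}r^{3/2})$ on the model surface whose graph $\cB(R,\tau)$ has its load in $T$. The graph is minimal near the neck and on the lower sheet. It depends continuously on $\tau$ and on $R$ in the $C^2$ topology.
\end{lemma}

\begin{proof}
We solve for $w$ so that $\cH$ agrees with its value on $C(q,P)$ outside the control region and vanishes on the neck and the sheets. We measure $w$ with the weight $r^{3/2}$ and the error with the weight $r^{-1/2}$, in scale-invariant H\"older norms.

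On the neck and the sheets the metric differs from $g(q)$ by $O(r+\tau|\log\tau|)$, and the catenoid has curvature $O(\tau r^{-2})$. So the error is
\[
O(1+\tau^2r^{-2}|\log\tau|)\quad\text{for } r\le2r_1 .
\]
Since $R$, $c$ and the catenoid solve their respective equations, the error is
\[
O(\tau r^{-1}+\tau^2r^{-2}|\log\tau|+\tau|\log\tau|)\quad\text{for } r\geq 2r_1 .
\]
Its weighted norm is therefore at most $Cr_1^{1/2}=C\tau^{3/8}$.

On the catenoid the Jacobi operator is a multiple of $\partial_s^2+\partial_\vartheta^2+2\sech^2s$, and it has a bounded right inverse in the weight $(\cosh s)^{3/2}$. The Fourier modes of order at most one are integrated outwards from the waist, and the others are handled by the maximum principle (cf.\ \cite{MP}). On $C(q,P)$, given a right-hand side which is $O(r^{-1/2})$, apply $\cL^{-1}$ and then remove the $1$-jet at $q$ as in Lemma \ref{pert}(2). This gives a bounded right inverse with weight $r^{3/2}$, modulo terms supported in the control region.

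The linearized operator of the model surface is close to the first operator where $r$ is small. It is close to the second on the upper part where $r\ge\tau^{1/2}$. Split the right-hand side at a small fixed radius, extend it across the boundary of the lower sheet, and apply the two right inverses. Patch the results with logarithmic cutoffs, whose scale-invariant derivatives are as small as we like. This gives an approximate right inverse with error of norm at most $\frac12$, and hence a uniformly bounded right inverse.

The nonlinear terms are $O(\|w\|^2)$ pointwise, with the corresponding Lipschitz bound, so the contraction principle produces $w$. The construction is the same for smaller H\"older exponents, and this gives the continuity.
\end{proof}

The image of the waist of the catenoid is the \emph{waist} of $\cB(R,\tau)$. It divides $\cB(R,\tau)$ into two embedded parts, which may cross each other.

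For the rest of this section, $f$ is a smooth function on a small ball $B$ about a point $x_0$. We assume that $f(x_0)=0$, $\nabla f(x_0)\ne0$, and that the boundary of $\{f\le0\}$ has positive mean curvature at $x_0$. Put $T=B\cap\{f>0\}$.

\begin{lemma}[Anchors]\label{anchors}
For every plane $P\subset T_{x_0}M$ there is a closed connected embedded surface in $B$ which is tangent to $P$ at $x_0$, meets $T$, and has its load in $T$.
\end{lemma}

\begin{proof}
Choose a chart centered at $x_0$ in which $\{f\le0\}=\{z\le\phi(x)\}$ and $\nabla\phi(0)=0$. Adding a suitable positive multiple of $|x|^2$ to the $2$-jet of $\phi$ gives a $2$-jet that satisfies the minimal surface equation at $0$. The implicit function theorem on a small disk then gives a minimal graph $c$, tangent to $\phi$ at $0$, with $c\ge\phi+\delta|x|^2$ for some $\delta>0$. Close it up to a thin embedded sphere by adding a cap above it, inside $T$. This settles the case of the horizontal plane $P_0$.

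By Lemma \ref{pert}(2) this sphere belongs to a family $C(q,P')$ as above. Now let $P\neq P_0$. Apply Lemma \ref{neck} with $P'=P_0$, with $R$ the restriction of the graph of $C(q,P_0)$, with $\rho=\tau^{9/20}$, and with $q=x_0-z_0e_z+\tau\xi$ for bounded $\xi\in\R^3$. As $\tau\to0$, the neck, rescaled by $\tau^{-1}$ about $x_0$, converges in $C^1$ to the standard catenoid translated by $\xi$. The Gauss map of the catenoid is a diffeomorphism onto the sphere minus its poles. By Brouwer's theorem we can therefore choose $\xi$ so that the neck is tangent to $P$ at $x_0$.

Since $\tau^{3/8}\rho^{3/2}=o(\tau)$, the two sheets are disjoint for $r\le\rho$. Since $\tau|\log\tau|=o(\rho^2)$, both lie above $\phi+\frac\delta2r^2$ for $r\ge\rho/2$. Continue the lower sheet as a graph between $\phi$ and the upper sheet, and close it up inside $T$ around the outside of the first sphere.
\end{proof}

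By Lemma \ref{pert}(2) and compactness, there is a ball $B_0\subset B$ about $x_0$ such that finitely many families $C(q,P)$ as above cover all pairs $(q,P)$ with $q\in\overline{B}_0$. Their members lie in $B$ and have their loads in $T$. We call them \emph{anchors}. The ball $B_0$ depends only on $f$, $B$ and $g$.

\section{Scherk Handles}\label{sec:handles}

In this section we remove one circle of self-intersection.

\begin{proposition}\label{handles}
Let $X:\Sigma\to M$ be a smooth immersion of a closed surface. Suppose that its load lies in an open set $V$ which meets every component. Let $N_1,N_2\subset\Sigma$ be disjoint annuli, each embedded by $X$, whose images meet transversally and exactly along their common core circle $\gamma$.

Then there is a sequence of smooth closed immersed surfaces with load in $V$, obtained by replacing $N_1\cup N_2$ with an embedded surface. They converge to $X$ in the Hausdorff distance, and in $C^1$ away from the two preimages of $\gamma$.
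\end{proposition}

Other sheets of $X$ may cross $\gamma$. They play no role.

We may assume that $X$ is minimal near the two preimages of $\gamma$. To see this, solve $\cH=0$ formally along these curves with zero Cauchy data. The Taylor coefficients of the solution are supported in the load. Borel's lemma and a cutoff give a $C^1$-small perturbation, supported in $V$, after which $\cH$ vanishes to infinite order along the curves. Now remove $\cH$ from strips of width $\delta$ by Lemma \ref{pert}(1). This moves the surface by $O(\delta^2)$, so the new double curve lies inside the strips.

Take a control region in $V$ away from the curves. Let $h=\cH(0)$ and
\[
\mathcal A=\area-\int hu+\frac\kappa2\int\beta u^2 .
\]
This makes sense for any surface that is a small normal graph $u$ over the supports of $h$ and $\beta$. The critical points of $\mathcal A$ have their load in $V$. In this section $\cH$ and $\cL$ denote the gradient and the Hessian of $\mathcal A$. At $X$ the gradient vanishes and the Hessian is invertible.

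\subsection{The model}
For $0<\theta<\pi/2$, Scherk's surface is
\[
\cos^2\theta\,\cosh\frac{Y_1}{\cos\theta}-\sin^2\theta\,\cosh\frac{Y_2}{\sin\theta}=\cos z .
\]
Let $S=S_\theta$ be its quotient by $z\mapsto z+2\pi$. Denote its unit normal by $\nu$, and let $L_S=\Delta+|A|^2$. We call a function \emph{decaying} if it and all its derivatives are $O(e^{-\delta r})$ for every $\delta<1$, where $r$ is the following coordinate. The surface $S$ has four ends, with directions $e_l=(\pm\cos\theta,\pm\sin\theta)$ and limiting normals $\nu_l$. On each end $r=Y\cdot e_l$ and $z$ are coordinates, and $Y=re_l+b_l+\text{decaying}$ for a constant vector $b_l$. We extend $r$ to a positive function on $S$.

The Gauss map is a conformal diffeomorphism from $S$ onto the unit sphere minus four points of the equator. It turns $L_S$ into a multiple of $\Delta_{\mathbb S^2}+2$. (See \cite{Kap97} for these facts, and \cite{MontielRos} for the use of this change of variables.) We need three consequences.

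First, let $e$ be decaying. By the Fredholm alternative on the sphere, $L_Sf=e$ has a solution which equals $\lambda_lr+\text{constant}+\text{decaying}$ on the $l$-th end if and only if
\begin{equation}\label{solv}
\int_Se\,\nu=2\pi\sum_l\lambda_l\nu_l .
\end{equation}

Second, under the central symmetry of $S$ the normal is odd and the second fundamental form is even. So for every constant matrix $E$,
\begin{equation}\label{odd}
\int_S\langle A,E\rangle\,\nu=0 .
\end{equation}

Third, a \emph{cell} $D=\{i\pi\le z\le(i+1)\pi\}$ corresponds to a hemisphere. On its boundary $\nu_z=0$, and the horizontal components of $\nu$ have vanishing conormal derivative. Put $\|w\|_D^2=\int_D|\nabla w|^2+e^{-r/2}w^2$. If $w$ is orthogonal to the components of $\nu$ in $L^2(|A|^2)$, then
\begin{equation}\label{cell}
\int_D|\nabla w|^2-|A|^2w^2\ \ge\ c\|w\|_D^2-C\Big(\int_{\partial D}w\,\partial_n\nu_z\Big)^2 .
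\end{equation}
Indeed, the last integral is a multiple of the mean of $w$ over the equator. If it vanishes, the rotationally symmetric part of $w$ satisfies the Dirichlet condition, for which the first eigenvalue is $2$. The other Fourier modes have Neumann eigenvalues at least $2$. So the quadratic form is nonnegative on this hyperplane, and it vanishes only on the components of $\nu$. The zeroth order terms are compact, and \eqref{cell} follows. For the same reason it holds uniformly for cells truncated at large $r$.

\subsection{Approximate solutions}
Let $(y,s)$ be Fermi coordinates along $\gamma$, with a frame in which the four wings of $N_1\cup N_2$ have the directions $e_l$ of $S_{\theta(s)}$. Let $\hat\Sigma$ be $\Sigma$ cut along the two preimages of $\gamma$. Near its four boundary circles choose coordinates $(s,t)$, $0\le t\le t_0$, with $X=(te_l+O(t^2),s)$. The constant $t_0$ is small and fixed.

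Let $\mathcal X$ be the bundle over $\gamma$ with fibers $S_{\theta(s)}$. We consider the following \emph{data}, smooth in a parameter $\tau$ up to $\tau=0$:
\begin{itemize}
\item a positive function $\omega(\tau,s)$;
\item maps $X_\tau:\hat\Sigma\to M$ with $X_0=X$, which are normal graphs outside the collars;
\item a map $\Phi=(0,s)+\tau G$ from $\mathcal X$ into the coordinate tube, where $G|_{\tau=0}$ is $(Y/\omega,0)$ plus a horizontal vector depending on $s$.
\end{itemize}
We require that on each end, for $t=\tau r/\omega\le t_0$,
\[
\Phi=X_\tau(s,t)+\tau w,\qquad w\text{ decaying}.
\]
For $\psi\in\R/2\pi\mathbb Z$, restrict $\Phi$ to the leaf
\[
z=\psi+\frac1\tau\int_0^s\omega .
\]
Cut off $w$ for $t_0/2\le t\le 3t_0/4$, which causes exponentially small errors, and continue by $X_\tau$. If $\int_\gamma\omega=2\pi m\tau$ with $m$ an integer, we get a closed surface $\Sigma_\psi$. For large $m$ this equation has a solution $\tau=\tau_m\to0$.

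A vector $\xi$ tangent to a fiber corresponds to the vector $\xi+\tau\omega^{-1}(dz(\xi)+O(\tau))\partial_s$ tangent to a leaf. It follows that $\tau H$ is a function on $\mathcal X$ which is smooth up to $\tau=0$. At $\tau=0$ it is the Euclidean mean curvature of $G+(0,z/\omega)$ on each fiber, and this is zero. On the ends, $\tau H-\tau H(X_\tau)$ is decaying. We say that the data have \emph{order $j$} if $\cH(X_\tau)$, this decaying function, and $\tau H$ on compact parts of $\mathcal X$ are all divisible by $\tau^j$. The coefficient $e_j$ of $\tau^j$ in $\tau H$ is then decaying.

\begin{lemma}\label{formal}
There are data of every order.
\end{lemma}

\begin{proof}
We first derive a conservation law. Let $\xi$ be a vector field on $\mathcal X$ with $d\psi(\xi)=1$ and $ds(\xi)=O(\tau)$, equal to $\partial_z$ far out on the ends. Let $\dot\Phi=d\Phi(\xi)$, which is decaying. For a test function $\chi(s)$, integrate $\frac{d}{d\psi}\int_{\Sigma_\psi}\chi$ over a period of $\psi$. The first variation formula gives
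\[
\iint\chi\,\langle\vec H,\dot\Phi\rangle\,dA\,d\psi=\iint\chi'\,ds(\xi-\dot\Phi^\top)\,dA\,d\psi .
\]
To leading order in $\tau$,
\[
\dot\Phi^\perp=-\frac\tau\omega\nu_z\nu,\qquad
ds(\xi-\dot\Phi^\top)=-\frac\tau\omega\nu_z^2,\qquad
dA\,d\psi=\frac\tau\omega\,dA_S\,ds .
\]
Hence the fiber integral on the right defines a smooth function $\cN(\tau,s)$ with
\begin{equation}\label{cons}
\cN(0,s)=\omega^{-2}\int_S\nu_z^2,\qquad
\partial_s\cN=-\omega^{-2}\int_S\langle\vec H,\nu\rangle\,(\nu_z+O(\tau)),
\end{equation}
where the last error term is decaying.

To start, take $\omega^2=\int_{S_{\theta(s)}}\nu_z^2$, take $G=(Y/\omega,0)$ on a compact part of $\mathcal X$, and take $X_\tau=X+\tau b_l/\omega$ near the boundary circles. After patching, these data have order $1$, and $\cN(0,s)=1$. Now suppose that we have data of order $j$. We improve them in two steps.

\emph{The vertical component.} By \eqref{cons}, $\cN$ is independent of $s$ modulo $\tau^{j-1}$. Moreover $\int_Se_j\nu_z=0$ if the coefficient of $\tau^{j-1}$ in $\cN$ is also constant. For $j=1$ this is so. For $j\ge2$, add $\tau^{j-1}\dot\omega(s)$ to $\omega$, and add to $G$ the resulting change of $(Y/\omega,0)$. On the ends this is done by changing $X_\tau$ by $O(\tau^j)$ and $w$ by $O(\tau^{j-1})$. To order $\tau^{j-1}$ this is a dilation of the model in each fiber, so the data still have order $j$. The coefficient of $\tau^{j-1}$ in $\cN$ changes by $-2\dot\omega/\omega$. We choose $\dot\omega$ to make it constant. Thus $\int_Se_j\nu_z=0$.

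\emph{The remaining error.} Let $\cV$ be a vector field along $X$ on $\hat\Sigma$ which is normal outside the collars and takes the same horizontal value $\ba(s)$ on all four boundary circles. Add $\tau^j\cV$ to $X_\tau$, and add $\tau^{j-1}\ba+\tau^jU$ to $G$. Here $U$ is vector valued, and on each end
\[
U=\omega^{-1}r\,\partial_t\cV(s,0)+\text{constant}+\text{decaying}.
\]
The constant is absorbed into $X_\tau$ at order $\tau^{j+1}$ and the decaying part into $w$. The two prescriptions then agree to higher order and can be patched.

The coefficient of $\tau^j$ in $\cH(X_\tau)$ changes by $\cL\cV^\perp$. The translation by $\tau^j\ba(s)$ changes the pulled back metric, to leading order, by $\tau^j$ times a matrix that is constant on each fiber. So $e_j$ changes by
\[
\omega^2L_S(U\cdot\nu)+\langle A,E(s)\rangle
\]
for some matrix $E(s)$. By \eqref{solv}, \eqref{odd} and the first step, we can choose $U$ to cancel $e_j$ provided that $\sum_l(\partial_t\cV)^\perp$ equals a given horizontal vector at each $s$.

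The normals of $N_1$ and $N_2$ form a basis of the horizontal plane. So this condition prescribes the jumps of the conormal derivative of $v=\cV^\perp$ across the two preimages of $\gamma$; the terms involving $\ba$ cancel between opposite wings. Since $\cL$ is invertible on $\Sigma$, there is a continuous, piecewise smooth $v$ which has these jumps and cancels the coefficient of $\tau^j$ in $\cH(X_\tau)$. Its values on the two curves determine $\ba$. We then choose $\cV$ and $U$ accordingly, and the new data have order $j+1$.
\end{proof}

\subsection{The linear estimate}
Fix data of large order $J$, and let $\tau=\tau_m$. From now on $\cL$ is the Hessian of $\mathcal A$ on $\Sigma_\psi$, and $Q$ is its quadratic form. Let $Z$ be $-\tau^{-1}$ times the normal velocity of the family $\Sigma_\psi$. Then $Z$ vanishes near and beyond $t=t_0$, and
\[
Z=\omega^{-1}\nu_z+O(\tau e^{-r/2}),\qquad \cL Z=O(\tau^{J-C}).
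\]
The second estimate comes from differentiating the error in $\psi$.

\begin{lemma}\label{linear}
There is $N$ such that, for $J$ large and then $m$ large, $\|u\|_{L^2}\le\tau^{-N}\|\cL u\|_{L^2}$ for all $\psi$ and all $u\perp Z$.
\end{lemma}

\begin{proof}
Suppose that along a sequence $u\perp Z$, $\|u\|_{L^2}=1$ and $\|\cL u\|_{L^2}\le\tau^N$, where $J\geq N$. Then $\|u\|_{H^2}\le\tau^{-C}$. We call a term negligible if it is $O(\tau^{N-C})$ with $C$ independent of $N$ and $J$, and we omit such terms from the formulas.

\emph{Step 1: decomposition into cells.} Divide the part $t\le t_0$ into cells $D_i=\{i\pi\le z\le(i+1)\pi\}$, $i\in\mathbb Z/2m\mathbb Z$. Let $\Gamma_i=D_i\cap D_{i+1}$, with conormal $n$ pointing into $D_{i+1}$. After scaling by $\omega/\tau$, we identify $D_i$ with a truncated model cell. The metrics differ by $O(\tau(1+r))$, and the potentials differ by $O(\tau e^{-r/2}+\tau^2)$. On $D_i$ write
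\[
u=\zeta_iZ+u_i,\qquad u_i=\ba_i\cdot\nu+w_i ,
\]
where $\zeta_i\in\R$, $\ba_i$ is a horizontal vector, $\nu$ is the model normal, and $w_i$ is orthogonal to the components of $\nu$ as in \eqref{cell}. Put
\[
d_i=\zeta_{i+1}-\zeta_i,\qquad \epsilon_i=\|w_i\|_{D_i},\qquad M_i=|\ba_i|+\epsilon_{i-1}+\epsilon_i+\epsilon_{i+1}.
\]

On $\Gamma_i$ we have $Z=O(\tau e^{-r/2})$, while $\partial_nZ\neq0$ on its compact parts. Comparing the two traces of $u$ on $\Gamma_i$ bounds $\ba_{i+1}-\ba_i$. Testing the equation with a bump function centered on $\Gamma_i$ bounds $d_i$, since the kink of $d_iZ$ must be balanced by the other terms. Together these give
\begin{equation}\label{incr}
|d_i|+|\ba_{i+1}-\ba_i|\le C(\epsilon_i+\epsilon_{i+1}+\tau|\ba_i|).
\end{equation}
By interior estimates, $u_i=u-\zeta_iZ$ and its gradient are then bounded in $L^2$ on unit segments of $\Gamma_{i-1}\cup\Gamma_i$ by $C(1+r)M_i$.

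\emph{Step 2: a G\aa rding inequality.} By Green's formula the flux
\[
\varpi=\int_{\Gamma_i}u\,\partial_nZ-Z\,\partial_nu
\]
is independent of $i$. It does not change if we replace $u$ by $u_i$. Hence
\begin{equation}\label{flux}
\int_{\Gamma_{i-1}}u_i\,\partial_nZ=\varpi+O(\tau M_i),\qquad \int_{\Gamma_i}u_i\,\partial_nZ=\varpi+O(\tau M_i).
\end{equation}
Subtracting, we see that the boundary integral in \eqref{cell} for $w_i$ is $O(\tau M_i)$. In the model, $\ba_i\cdot\nu$ is a Jacobi field with Neumann boundary conditions. So for small $t_0$,
\begin{equation}\label{Qi}
Q_{D_i}(u_i)\ge c\,\epsilon_i^2-C\tau M_i^2-C\int_{D_i}u_i^2 ,
\end{equation}
where the last integral is in the unscaled metric. Next, integration by parts in the terms containing $Z$ gives
\[
\sum_iQ_{D_i}(u)=\sum_iQ_{D_i}(u_i)+\sum_i\int_{\Gamma_i}(d_i^2Z-2d_iu_i)\,\partial_nZ .
\]
Since $\sum d_i=0$, the last sum is $O(\tau\sum M_i^2)$ by \eqref{incr} and \eqref{flux}.

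Let $\hat\Sigma_\tau=\hat\Sigma\setminus\{t<\sqrt\tau\}$. On this set $Z$ and $\nu-\nu_l$ are negligible. Regard the $\ba_i$ as a step function $\ba$ on $\gamma$, so that $\|\ba\|^2_{L^2}$ is comparable to $\tau\sum|\ba_i|^2$. The mean square of $w_i$ at distance $r$ is at most $C(1+r)\epsilon_i^2$. Therefore, on each wing,
\begin{equation}\label{trace}
\int_{\{t=\sqrt\tau\}}|u-\ba\cdot\nu_l|^2\,ds\le C\sqrt\tau\sum\epsilon_i^2+C\tau^2\|\ba\|_{L^2}^2 ,
\end{equation}
and also
\[
\sum_i\int_{D_i\cap\{t\le\sqrt\tau\}}u_i^2\le C\sqrt\tau\,\|\ba\|_{L^2}^2+C\tau\sum\epsilon_i^2 .
\]
The $\nu_l$ span the horizontal plane. So \eqref{trace} and the trace inequality bound $\|\ba\|^2_{L^2}$ by an arbitrarily small multiple of $\int_{\hat\Sigma_\tau}|\nabla u|^2+\sum\epsilon_i^2$ plus a multiple of $\int_{\hat\Sigma_\tau}u^2$. Outside the cells $Q$ satisfies the usual G\aa rding inequality, and $Q(u)$ is negligible. Summing \eqref{Qi}, we obtain
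\begin{equation}\label{garding}
\mathcal E^2:=\sum\epsilon_i^2+\|\ba\|_{L^2}^2+\|u\|^2_{H^1(\hat\Sigma_\tau)}\le C\|u\|^2_{L^2(\hat\Sigma_\tau)} .
\end{equation}
By \eqref{incr} and $u\perp Z$, we have $1\le\|u-\zeta_0Z\|_{L^2}\le\tau^{-C}\mathcal E$. So for large $N$ all the omitted terms are small compared with $\mathcal E$ and $\mathcal E^2$. Renormalize so that $\mathcal E=1$. By \eqref{garding}, a subsequence converges to a nonzero normal field $v\in H^1(\hat\Sigma)$. By \eqref{trace} its traces on opposite wings agree, so $v\in H^1(\Sigma)$.

\emph{Step 3: the limit equation.} Let $\varphi_0$ be a smooth normal field on $\Sigma$. By transversality, near the two preimages of $\gamma$ it is the normal part of a single ambient vector field $\cV$. Use $\cV$ to define a corresponding normal field $\varphi$ on $\Sigma_\psi$. On the cells, the variation of mean curvature under the flow of $\cV$ gives
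\[
\cL\varphi=\pm2\langle A,\nabla\cV\rangle+O(1).
\]
The integral $\int u\,\cL\varphi$ is negligible. Its part over $\hat\Sigma_\tau$ tends to $\int_\Sigma v\,\cL\varphi_0$. We check that the three remaining contributions tend to zero.

The $w_i$ contribute $O(\tau\sum\epsilon_i)+o(1)=o(1)$. For the terms $\ba_i\cdot\nu$, group the cells in pairs. By \eqref{odd} the leading terms cancel over each pair, which leaves
\[
O\Big(\tau\sum|\ba_{i+1}-\ba_i|+\tau^{3/2}\sum|\ba_i|\Big)=O(\sqrt\tau).
\]
Finally, by Green's formula and summation by parts, the terms $\zeta_iZ$ contribute
\[
\pm\sum_id_i\int_{\Gamma_i}\varphi\,\partial_nZ-Z\,\partial_n\varphi .
\]
On $\Gamma_i$ the function $\varphi$ is the normal part of a constant vector, up to $O(\tau(1+r))$. In the model, $\int_{\Gamma_i}\nu\,\partial_n\nu_z=0$, by the symmetry $Y\mapsto-Y$ and because $\nu_z=0$ there. So each integral is $O(\tau)$, and the sum is $O(\sqrt\tau)$ by \eqref{incr}.

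Thus $\cL v=0$ on $\Sigma$. This contradicts the invertibility of the Hessian at $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{handles}]
By Lemma \ref{linear} and elliptic estimates, the compression of $\cL$ to $Z^\perp$ has an inverse which is bounded by $\tau^{-C}$ in H\"older norms, with $C$ independent of $J$. The nonlinear terms also have polynomial bounds, while the error is $O(\tau^{J-C})$. For large $J$ the contraction principle gives $u_\psi\perp Z$ whose graph over $\Sigma_\psi$ satisfies $\cH=\lambda(\psi)Z$. It depends smoothly and periodically on $\psi$, and both $u_\psi$ and $\partial_\psi u_\psi$ are $O(\tau^{J-C})$.

The derivative of $\mathcal A$ along this family is $-\tau\lambda(\psi)\int Z(Z+O(\tau^{J-C}))$. At a maximum point of $\mathcal A$ we therefore have $\lambda=0$, and the surface is a critical point of $\mathcal A$. Near $\gamma$ it is close to Scherk's surface at scale $\tau$. Farther out it consists of four graphs over the wings, which separate linearly. So the part that replaces $N_1\cup N_2$ is embedded, and the convergence is clear.
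\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

In this section we assume \eqref{H}. Let $K$ be a compact set and $\Sigma$ a smooth closed embedded surface. We say that $\Sigma$ can be \emph{$K$-approximated} by a class of smooth closed embedded surfaces if, for every $\delta>0$, the class contains a surface $\Sigma'$ such that
\begin{itemize}
\item $\Sigma$ lies in the $\delta$-neighborhood of $\Sigma'$, and
\item the image of $\Sigma$ under some compactly supported diffeomorphism of $M$, within $\delta$ of the identity in $C^1$, agrees with $\Sigma'$ near $K$.
\end{itemize}
Such approximations can be composed. Let $f$, $B$, $T$ and $B_0$ be as in Lemma \ref{anchors} and the paragraph that follows it.

\begin{proposition}[Moving the load]\label{move}
Let $V\supset T$ be open and let $K$ be a compact set disjoint from $\overline B$. Every smooth closed embedded surface $\Sigma$ with load in $B_0\cup V$ can be $K$-approximated by surfaces with load in $V$.
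\end{proposition}

\begin{proof}
Add a small sphere in $T\cap B_0$, and use thin embedded tubes in $B_0$ to connect it to all the components that meet $B_0$. Any other component has nonempty load by \eqref{H}, so it meets $V$. We can thus fix a control region $W$ with closure in $V$. Every change made below is an arbitrarily small $C^1$ perturbation outside $B$, and it leaves $\Sigma$ in an arbitrarily small neighborhood of the new surface.

\emph{Step 1: concentrating the load on convex patches.} Cover $\Sigma$ by finitely many isothermal charts, and extend them to charts $(x,z)$ by the normal exponential map. After a linear rescaling these are nearly Euclidean near any given point of $\Sigma$. There are $\Lambda_0$ and $r_0$ such that, in these charts, the anchors with nearly horizontal tangent plane satisfy the assumptions of Section \ref{sec:necks}, with $|c-a|\le\Lambda_0r^2$.

Write $\cH(0)=h_1+h_2$, with $h_1$ supported in $B_0\setminus\overline W$ and $h_2$ supported in $V$. For small $\ell$, cover the support of $h_1$ by disjoint cells of diameter $O(\ell)$, each containing a coordinate disk of radius $\ell$. In each cell choose two disks $D_\pm$ of radius $\delta\ell$ whose concentric disks of radius $\ell/4$ are disjoint and well inside the cell. Let $\chi$ be a cutoff, supported in the cell, which equals $1$ on these larger disks. On the cell, replace $h_1+h_2$ by
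\[
(1-\chi)h_2+\delta^{-2}(b_+1_{D_+}-b_-1_{D_-}),
\]
where $1\le b_\pm\le C$ are chosen to preserve the integral. The change has mean zero on each cell. So it equals $\Div\Psi$ with $\|\Psi\|_{C^{1/2}}\le C\delta^{-3/2}\ell^{1/2}$, by the $W^{1,4}$ estimate for the divergence equation at scale $\ell$. For fixed $\delta$ and small $\ell$, Lemma \ref{pert} gives a piecewise smooth embedded graph $u_0$, with the same bound on $\|u_0\|_{C^{1,1/2}}$.

Subtract the tangent plane of $u_0$ at the center of $D_\pm$, rescale $x$ by $\ell^{-1}$ and $u_0$ by $\ell^{-2}$, and let $\ell\to0$. The rescaled functions are $O(\delta^{-3/2})$ on the disk of radius $\frac14$. They subconverge, piecewise smoothly, to a function whose Laplacian is $\mp b\,\delta^{-2}1_{\{|x|<\delta\}}$ plus a bounded constant, with $b$ bounded above and below. Its Hessian on the small disk is $\mp\frac b2\delta^{-2}I+O(\delta^{-3/2})$. Choose $\delta$ small and then $\ell$ small. After reflecting $z$ if necessary, on each of the closed disks we have
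\begin{equation}\label{convex}
\nabla^2u_0<-2(\Lambda_0+2)I .
\end{equation}

We call these disks \emph{patches}. They have small slope and diameter much less than $r_0$, and the tangent planes along a patch all belong to one family of anchors. The rest of the load lies in $V$, and on the surface it is at a positive distance from the patches. From now on we perturb in the direction $\partial_z$ near the patches. By Lemma \ref{pert}(1), their properties persist under small perturbations that do not change $\cH$ near them.

\emph{Step 2: replacing a patch by necks.} We treat the patches one at a time. At each stage we have a closed immersed surface, divided by disjoint waists $\sigma_1,\dots,\sigma_n$ into compact embedded pieces $\Sigma^0,C_1,\dots,C_n$. The piece $\Sigma^0$ contains the untreated patches and has boundary $\bigcup\sigma_j$. The piece $C_j$ is orientable, lies in $B$, and has boundary $\sigma_j$. The load outside the untreated patches lies in $V$, and
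\begin{equation}\label{clean}
C_i\cap\sigma_j=\emptyset\qquad\text{whenever } i<j .
\end{equation}
Initially $n=0$.

Let $D$ be the next patch. On $D$ the surface is a graph $u_0$ with $\cH(u_0)=h_0>0$, where we use $dx$ as the reference measure. By Lemma \ref{pert}(2) we may assume that the $C_i$ are transverse to $D$. For a new small $\ell$, divide $D$ into cells $Q_k$ of diameter $O(\ell)$ with $\int_{Q_k}h_0=2\pi\ell^2$.

Let $C_1'$ be a large constant, to be fixed below. We can choose points $p_k$ and a radius $\rho=c\ell$ so that:
\begin{itemize}
\item the disks $D_{2\rho}(p_k)$ are disjoint and lie in $D$;
\item the point of the surface over $p_k$ is at distance at least $C_1'\ell$ from $\bigcup C_i$;
\item $p_k$ is within $C\ell$ of $Q_k$, except for $O(\ell^{-1})$ indices, for which it is within $C_2'\ell$.
\end{itemize}
Here $c$ and $C$ do not depend on $C_1'$, although $C_2'$ and the number of exceptions do. Indeed, by transversality the forbidden points lie within $O(C_1'\ell)$ of finitely many smooth arcs. They fill a small fraction of any disk of radius $C_2'\ell$ if $C_2'\gg C_1'$. So we can choose the $p_k$ one by one from a lattice of spacing $5\rho$, beginning with the cells far from the arcs.

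Let $\mathcal F$ be the set of tuples $(\varphi_k,\tau_k)$ of the following kind. We require $0.9\,\ell^2\le\tau_k\le1.1\,\ell^2$. The function $\varphi_k$ on $\partial D_\rho(p_k)$ is the sum of an affine function, whose $1$-jet at $p_k$ is within $\ell^{1/4}$ of that of $u_0$, and a function with $\|\cdot\|^*\le\Lambda\ell^2$. This set is convex, and it is compact in the $C^2$ topology.

Given such a tuple, let $R_k$ be the minimal graph over $D_\rho(p_k)$ with boundary values $\varphi_k$. Let $b_k$ be the lower sheet of $\cB_k=\cB(R_k,\tau_k)$. By \eqref{cat}, \eqref{sheets} and Lemma \ref{neck},
\[
b_k=R_k+\tau_k\log(\rho/r)+O^*(\eps\tau_k)\qquad\text{for }\rho/4\le r\le\rho,
\]
with an absolute constant once $\ell$ is small. Interpolate with a fixed cutoff to get a function $\tilde u_k$ which equals $R_k$ for $r\le\rho/4$ and $b_k$ for $r\ge\rho/2$. Then $f_k=\cH(\tilde u_k)$ is supported in $\{\rho/4\le r\le\rho/2\}$, and
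\[
|f_k|\le C,\qquad \mu_k:=\int f_k=2\pi\tau_k(1+O(\eps)),
\]
with constants independent of $\Lambda$ and $C_1'$. Add to $f_k$ a multiple of a standard bump function on this annulus, to get $\hat f_k$ with integral $2\pi\ell^2$.

Apply Lemma \ref{pert}(1) to the whole immersed surface with
\[
e=\sum_k(\hat f_k-h_01_{Q_k}).
\]
Each term is bounded and has mean zero. So $e=\Div\Psi$ with $\|\Psi\|_{C^{1/2}}\le C(C_2')\ell^{1/2}$. Moreover $|\Psi|\le C\ell$ outside a set of area $O(\ell)$, on which $|\Psi|\le C(C_2')\ell$. Hence the solution $u$ satisfies
\begin{equation}\label{est}
\|u\|_{C^{1,1/2}}\le C_3\ell^{1/2},\qquad\|u\|_{C^0}\le C_0\ell
\end{equation}
for small $\ell$. Neither constant depends on $\Lambda$, and $C_0$ does not depend on $C_1'$. We fix $C_1'$ much larger than $C_0$.

Put $u_1=u_0+u$ on $D$, and define
\[
\varphi_k'=(u_1-b_k+R_k)|_{\partial D_\rho(p_k)},\qquad \tau_k'=\tau_k+\ell^2-\frac{\mu_k}{2\pi}.
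\]
The graph $u_1$ is minimal for $\rho/2<r<2\rho$. By \eqref{est} and interior estimates, on $\partial D_\rho(p_k)$ it differs from its tangent plane at $p_k$ by $O(\ell^2)$ in $\|\cdot\|^*$, with a constant independent of $\Lambda$. So if $\Lambda$ is large and then $\ell$ is small, we have defined a continuous map of $\mathcal F$ into itself. By Schauder's theorem it has a fixed point.

At the fixed point $\hat f_k=f_k$, and $u_1=b_k$ on $\partial D_\rho(p_k)$. So $u_1$ and $\tilde u_k$ solve the same Dirichlet problem on a small disk, and they coincide. We may therefore replace the graph of $u_1$ over each $D_\rho(p_k)$ by $\cB_k$. The resulting surface is smooth and minimal near the former patch, and its new load lies in $T$. Add the lower parts of the $\cB_k$ to $\Sigma^0$, which remains embedded. Append the upper parts to the list $C_1,\dots,C_n$, in any order.

We must check \eqref{clean}. The old relations persist. By \eqref{est}, the old pieces move by $O(C_0\ell)$, and the new waist over $p_k$ is within $O(C_0\ell)$ of the old point over $p_k$. So the old pieces $C_i$ miss the new waists, by the choice of $C_1'$.

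Now let $i\ne j$ be two new indices. Since $u_1=R_i$ near $p_i$, the affine function $a_i$ used for $\cB_i$ is the tangent plane of $u_1$ at $p_i$. Let $x\in D$ with $r=|x-p_i|\ge\rho$. In \eqref{sheets}, both $z_0$ and $v_+$ are at least $\lambda\tau_i(|\log\ell|-C)$. The correction $w$ is $o(r^2)$. So over $x$ the upper sheet of $\cB_i$ has height at least
\[
a_i(x)-(\Lambda_0+1)r^2+1.7\,\ell^2|\log\ell| .
\]
By \eqref{convex} and \eqref{est},
\[
u_1(x)\le a_i(x)-(\Lambda_0+2)r^2+C_3\ell^{1/2}r^{3/2}\le a_i(x)-(\Lambda_0+1)r^2+C\ell^2 .
\]
The waist of $\cB_j$ has height at most $u_1+1.2\,\ell^2|\log\ell|$. So the upper sheet of $\cB_i$ passes strictly above it, and no other part of $\cB_i$ comes near it. This proves \eqref{clean}.

\emph{Step 3: removing the intersections.} When all the patches have been treated, the surface is smooth and its load lies in $V$. We merge the pieces by induction.

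Suppose that the surface consists of an embedded piece $\Sigma^{j-1}$, with boundary $\sigma_j\cup\dots\cup\sigma_n$, and the embedded pieces $C_j,\dots,C_n$, which satisfy \eqref{clean}. The piece $C_j$ misses $\sigma_{j+1},\dots,\sigma_n$. Near $\sigma_j$ it meets $\Sigma^{j-1}$ only along $\sigma_j$. So the rest of $C_j\cap\Sigma^{j-1}$ is a compact set in the interior of both pieces. By Lemma \ref{pert}(2) we may assume that the intersection is transverse. It then consists of finitely many disjoint embedded circles in $B$. Since $B$ and $C_j$ are orientable, each circle has annular neighborhoods in both pieces.

Apply Proposition \ref{handles} to the whole immersed surface along these circles, one after another. If the approximations are close enough, $\Sigma^{j-1}\cup C_j$ becomes an embedded piece $\Sigma^j$ with boundary $\sigma_{j+1}\cup\dots\cup\sigma_n$. The later pieces change slightly in $C^1$, so they stay embedded and \eqref{clean} persists. Finally $\Sigma^n$ is a closed embedded surface with load in $V$.
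\end{proof}

We may now combine this with the barriers $F_k$ of Proposition \ref{barriers}.

\begin{proposition}\label{step}
Every smooth closed embedded surface with load in $M\setminus F_k$ can be $K_k$-approximated by surfaces with load in $M\setminus F_{k+1}$.
\end{proposition}

\begin{proof}
Call an open set $U\subset M\setminus K_k$ \emph{movable} if, for every open $V\supset M\setminus F_{k+1}$, every smooth closed embedded surface with load in $U\cup V$ can be $K_k$-approximated by surfaces with load in $V$. The union of two movable sets is movable, as we see by moving them in turn. Since loads are compact, so is any union. Let $U^*$ be the largest movable set. It contains $M\setminus F_{k+1}$, so $Z=M\setminus U^*$ is a closed set with $K_k\subset Z\subset F_{k+1}$.

Suppose that $x_0\in Z\setminus K_k$ is exposed by a function $f$. Choose a small ball $B$ about $x_0$ with $\overline B\cap K_k=\emptyset$ and $T=B\cap\{f>0\}\subset U^*$. By Proposition \ref{move}, a load in $B_0\cup V$ can be moved into $U^*\cup V$, and from there it can be moved into $V$. So $B_0$ is movable, contradicting $x_0\in Z$.

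Thus $Z$ is $K_k$-trapped, and $Z\subset F_k$ by Proposition \ref{barriers}. In other words $M\setminus F_k$ is movable.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{main} and \ref{dense}]
Let $\Sigma_0$ be a union of small disjoint spheres, one in each of the given open sets. Its load lies in $M=M\setminus F_0$. By Proposition \ref{step} we find closed embedded surfaces $\Sigma_k$ with load outside $F_k$, such that $\Sigma_{k+1}$ approximates $\Sigma_k$ relative to $K_k$ as closely as we like. In particular $\Sigma_k$ is minimal near $K_k$.

Choose the errors so small that, for each $j$, the composition of the diffeomorphisms from the stages $k\geq j+1$ converges in $C^1$ to a diffeomorphism, and so that the preimages of $K_j$ under the partial compositions stay in $K_{j+1}$. On $K_j$ the surfaces $\Sigma_k$ then converge in $C^1$ to the image of $\Sigma_{j+1}$ under this diffeomorphism. The limit $\Sigma$ is a closed subset of $M$ and an embedded $C^1$ surface without boundary. It is stationary, and hence smooth and minimal. If the errors are small, $\Sigma$ passes close to every point of $\Sigma_0$, so it meets each of the given open sets. This proves Theorem \ref{dense}.

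If $M$ is closed, Theorem \ref{main} follows from \cite{Pitts}. If $M$ is noncompact, then either \eqref{H} fails, and there is nothing to prove, or Theorem \ref{dense} applies.
\end{proof}

\section{Remarks Related to Topology and Dimension}\label{sec:remarks}

The construction gives no bound on the genus, the index or the area growth of the surface. In particular it does not decide whether every Cartan--Hadamard $3$-manifold contains a properly embedded minimal \emph{plane}, which is another question raised in \cite{MR}.

If $M$ contains closed minimal surfaces, Theorem \ref{main} may return one of them. We have not shown that a noncompact $M$ must then also contain an unbounded example. A closed minimal surface has no exposed points, so our method gives no way to move a load off it.

Finally, Proposition \ref{handles} uses that the intersection of two sheets is a curve. We do not know whether Theorem \ref{main} holds for hypersurfaces in higher dimensions.

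\end{document}
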